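\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\R}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\bC}{\mathbb C}
\newcommand{\av}{\mathbb E}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The undecidability of the QWEP via finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
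We give a short proof of the theorem of Arulseelan, Goldbring, and Hart that an effectively enumerable theory of \cstar-algebras with an infinite-dimensional model carrying a unique, faithful trace must have a model without the QWEP. The undecidability comes from Slobodskoi's 1981 theorem on finite quotients of finitely presented groups. The proof does not assume $\operatorname{MIP}^*=\operatorname{RE}$, the internality theorem for relative commutants, or the failure of the Connes Embedding Problem.
\end{abstract}

\maketitle

\section{Introduction}

A \cstar-algebra $A$ has the \textbf{weak expectation property} if, whenever $A\subseteq B(H)$, the inclusion $A\to A^{**}$ extends to a ucp map on $B(H)$. Quotients of such algebras are said to have the \textbf{QWEP}. Kirchberg \cite{Ki} showed that the Connes Embedding Problem amounts to asking whether all \cstar-algebras have the QWEP, and the theorem $\operatorname{MIP}^*=\operatorname{RE}$ \cite{mip} implies that they do not. Those that do form an elementary class \cite{Go}, about which Arulseelan, Goldbring, and Hart \cite{AGH} proved the following:

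\begin{thm*}
The class of \cstar-algebras with the QWEP has no effectively enumerable axiomatization.
\end{thm*}

Their full statement is Theorem \ref{main} below. They deduce it from the fact that the hyperfinite II$_1$ factor $\R$ has an uncomputable universal theory \cite{GH}, which is in turn deduced from $\operatorname{MIP}^*=\operatorname{RE}$. Nearly all of the difficulty lies in this last theorem. It has recently received two proofs based on property (T), by Fu, Yu, Zhang, and Zhao \cite{FYZZ} and by Fu, Qin, Xu, and Yao \cite{FQXY}. These run to some fifty and ninety pages, and both build on the theorem of Alekseev, Liu, and Thom \cite{ALT} that the commutant of a Kazhdan group in a matrix ultraproduct is \textbf{internal}, that is, an ultraproduct of subalgebras.

In this note, that whole chain of results is replaced by the following statement, which we prove in full. We say that a word \textbf{survives} in a group $G$ if its image in some finite quotient of $G$ is nontrivial.

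\begin{thm*}
For every finitely presented group $G$, there are a recursively presented group $\Lambda$ and a computable map $w\mapsto z_w$ on words such that $w$ survives in $G$ exactly when $z_w$ has trace zero in some unitary representation of $\Lambda$ in a matrix ultraproduct.
\end{thm*}

Survival is undecidable by a theorem of Slobodskoi \cite{Sl}, and Section 2 derives the first theorem from this, using Kirchberg's work and the completeness theorem in the manner of \cite{AGH,GH}. Beyond textbook material, the proof of the second theorem needs only property (T) for elementary matrix groups and two classical matrix inequalities, recalled in Section 3. It has two steps. In Section 4 we cut a representation down to an irreducible one. In Section 5 we find, in an irreducible representation, a set of self-adjoint unitaries that falls into well separated clusters permuted by $G$. The same clustering occurs in the matrix algebras, where there are only finitely many clusters.

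Both steps owe much to earlier work. The first is a weak form of the expander decomposition in \cite{ALT}. Choosing pieces of least size is Kun's idea \cite{Kun}, and orthogonalizing them by differences of resolvents is from \cite{ALT}. Our argument is shorter because it looks for only one piece, applies property (T) to only one vector, and controls the resolvents by a brief argument with flags of subspaces. The closest precedent for the second step is \cite[Section 3.6]{FYZZ}, where one also passes to an ergodic component, corrects and separates $\pm1$-valued functions, and obtains a finite structure from their clusters. Such cluster arguments go back to Kun and Thom \cite{KT}. Forcing commutativity through the center of an auxiliary Kazhdan group appears in \cite{FQXY}, and block triangular Kazhdan groups with large center appear in \cite{dC}. What is different here is that the commutative algebra is never modeled by matrix subalgebras, so internality is not needed, and that over a large finite field the correction reduces to the linearity test of \cite{BLR}. The papers \cite{mip,FYZZ,FQXY} prove more than we do: we make no claims about games or running times.

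Our conventions on effectively enumerable theories in continuous logic are those of \cite[Section 2]{GH}.

\section{From finite quotients to the QWEP}

A \textbf{matrix ultraproduct} is a tracial ultraproduct $M=\prod_\cU M_{d_n}(\bC)$, where $\cU$ is a nonprincipal ultrafilter on $\mathbb N$. A \textbf{representation} of a group in $M$ is a homomorphism into the unitary group of $M$. Normalized traces are denoted by $\tau$. Here is the precise form of the second theorem above; Sections 3--5 are devoted to its proof.

\begin{thm}\label{group}
Let $G$ be a finitely presented group. There are a finitely generated group $\Lambda$, whose trivial words can be effectively enumerated, and a computable map $w\mapsto z_w$ from words in the generators of $G$ to words in the generators of $\Lambda$, for which the following are equivalent:
\begin{enumerate}
\item $w$ survives in $G$.
\item $\tau(\pi(z_w))=0$ for some finite-dimensional unitary representation $\pi$ of $\Lambda$.
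\item $\tau(\pi(z_w))=0$ for some representation $\pi$ of $\Lambda$ in a matrix ultraproduct.
\end{enumerate}
\end{thm}

We combine it with three classical results.

\begin{fact}[{Slobodskoi \cite{Sl}; see \cite[Theorem 2.1]{BW}}]\label{slob}
There is a finitely presented group $G$ such that no algorithm decides which words survive in $G$.
\end{fact}

\begin{fact}[{Kirchberg \cite{Ki}; see \cite[Section 4 and Corollary 6.2]{Oz}}]\label{kirch}
If $B$ is a separable \cstar-algebra with the QWEP and $\tau$ is a tracial state on $B$, then the GNS closure $\pi_\tau(B)''$ has the QWEP. A tracial von Neumann algebra with separable predual and the QWEP has a trace-preserving embedding into a matrix ultraproduct.
\end{fact}

\begin{fact}[{Completeness theorem \cite{BYP}}]\label{complete}
A theory in a computable continuous language has no model if and only if it proves a contradiction. Hence there is a procedure which, given an enumeration of a theory, halts exactly when that theory has no model.
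\end{fact}

We can now prove \cite[Theorem 2.1]{AGH}.

\begin{thm}\label{main}
Let $T$ be a theory of \cstar-algebras. Assume that:
\begin{enumerate}
\item every model of $T$ has the QWEP, and
\item some infinite-dimensional model $A$ of $T$ has a unique tracial state, and this state is faithful.
\end{enumerate}
Then $T$ is not effectively enumerable.
\end{thm}

\begin{proof}
Apply Theorem \ref{group} to the group $G$ of Fact \ref{slob}, and let $s_1,\ldots,s_l$ be the generators of $\Lambda$. Add to the language a symbol $\tau$ and constants $x_1,\ldots,x_l$ in the unit ball. For a word $r$, always taken to be nonempty, let $r(x)$ be the result of substituting $x_i$ for $s_i$ and $x_i^*$ for $s_i^{-1}$. Let $T_w$ consist of $T$, the axioms for a \cstar-algebra with a contractive positive tracial functional $\tau$, and the conditions
\[
\tau(z_w(x))=0,\qquad \tau(r(x))=1\quad\text{for each word $r$ trivial in $\Lambda$}.
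\]

\noindent\textbf{Claim:} $T_w$ has a model if and only if $w$ survives in $G$.

\noindent\textbf{Proof of Claim:} If $T_w$ has a model, then it has a separable one $(B,\tau)$. Here $\tau$ is a state, since $\tau(x_1x_1^*)=1$. The only contraction of trace $1$ in $\pi_\tau(B)''$ is the identity, so $s_i\mapsto\pi_\tau(x_i)$ defines a unitary representation of $\Lambda$ in which $z_w$ has trace zero. By Fact \ref{kirch} and Theorem \ref{group}, $w$ survives.

Conversely, suppose that $w$ survives, and take $\pi:\Lambda\to U(d)$ as in Theorem \ref{group}(2). By assumption (2), the GNS closure of $A$ is a II$_1$ factor, so it contains $M_d(\bC)$ unitally. By Kaplansky density, each $\pi(s_i)$ is the $2$-norm limit of a sequence of contractions in $A$. Interpreting $x_i$ as this sequence makes the \cstar-ultrapower $A^\cU$, with the limit trace, a model of $T_w$. The claim is proved.

If $T$ were effectively enumerable, then Fact \ref{complete} would let us enumerate the words that do not survive. Those that do can be enumerated by searching through homomorphisms from $G$ to finite groups. This contradicts Fact \ref{slob}.
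\end{proof}

Taking $A$ to be the CAR algebra gives the first theorem of the introduction. The same argument recovers the main theorem of \cite{GH}, on which the remaining results of \cite{AGH} rest:

\begin{cor}
The universal theory of $\R$ is not computable.
\end{cor}

\begin{proof}
Otherwise, the tracial von Neumann algebras that embed into an ultrapower of $\R$ would have an effectively enumerable axiomatization $T$. Form $T_w$ as above, now in the language of tracial von Neumann algebras. Matrix algebras are models of $T$, and separable models of $T$ embed into matrix ultraproducts. So the Claim holds by Theorem \ref{group}, and we reach the same contradiction.
\end{proof}

\section{Reminders on ultraproducts and property (T)}

Let $M=\prod_\cU M_{d_n}(\bC)$. Limits in $n$ are taken along $\cU$, and ``for most $n$'' means for a set of $n$ in $\cU$. Contractions, projections, unitaries, and self-adjoint unitaries in $M$ lift to sequences of the same kind. Given a representation $\pi$ of $\Lambda$ in $M$, we fix unitary lifts $\pi_n(g)$ of each $\pi(g)$. We call $\pi$ \textbf{irreducible} if $\pi(\Lambda)'\cap M=\bC$. For sets $X_n$ of contractions, $\prod_\cU X_n$ is the set of elements of $M$ with a lift lying in $X_n$ for most $n$. We write $E_N$ for the trace-preserving expectation onto $N$.

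The norm $\|\cdot\|_2$ comes from $\tau$, while $\hs{\cdot}$ comes from the unnormalized trace $\Tr$.

\begin{fact}\label{ineq}
\

\begin{enumerate}
\item \textup{(Araki--Yamagami \cite{AY})} For rectangular matrices $x,y$ of the same shape, $\hs{\,|x|-|y|\,}^2\le2\hs{x-y}^2$.
\item \textup{(Connes \cite[Lemma 1.2.6]{Co})} For positive matrices $x,y$,
\[
\int_0^\infty\hs{1_{(\lambda,\infty)}(x^2)-1_{(\lambda,\infty)}(y^2)}^2\,d\lambda\le\hs{x-y}\hs{x+y}.
\]
\end{enumerate}
\end{fact}

A group with \textbf{property (T)} is finitely generated, and for each finite generating set $\Sigma$ there is a constant $C$ such that, in any unitary representation, every vector $\xi$ is within $C\max_{s\in\Sigma}\|s\xi-\xi\|$ of its projection onto the invariant vectors. This projection lies in the closed convex hull of the orbit of $\xi$. If a group is a product $\Gamma_1\cdots\Gamma_l$ of finitely many subgroups with (relative) property (T), then it has property (T). Indeed, a sufficiently almost invariant unit vector is moved very little by all of each $\Gamma_i$, and hence by the whole group. See \cite{BHV} for background.

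For a unital ring $S$, the group $\EL_n(S)$ is generated by the \textbf{elementary matrices} $e_{ij}(r)$, where $i\ne j$ and $r\in S$.

\begin{fact}[{\cite[Theorem 1.1]{EJ} and \cite[Section 2]{Ka}}]\label{T}
Let $S$ be a finitely generated unital ring and $n\ge3$. Then $\EL_n(S)$ has property \textup{(T)}, and $(\EL_2(S)\ltimes S^2,S^2)$ has relative property \textup{(T)}. Consequently $\EL_n(S)\ltimes S^n$ has property \textup{(T)}, whether $S^n$ consists of columns or of rows.
\end{fact}

\section{Existence of irreducible representations}

The aim of this section is to make a representation of a Kazhdan group irreducible while keeping a given element away from the identity. We first show that a version of the Gram--Schmidt process preserves almost invariance, with a constant independent of the number of steps.

\begin{lem}\label{GS}
Let $f_1,\ldots,f_m\in M_d(\bC)$ be projections. Put $r_0=1$, $r_j=(1+f_1+\cdots+f_j)^{-1}$, and $\xi_j=(r_{j-1}-r_j)^{1/2}$. Then:
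\begin{enumerate}
\item $\sum_j\xi_j^2\le1$, $\ \rank\xi_j\le\rank f_j$, and $\xi_j^2\ge\frac12r_{j-1}f_jr_{j-1}$.
\item $\sum_j\hs{[u,\xi_j]}^2\le8\sum_j\hs{[u,f_j]}^2$ for every unitary $u$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the sum telescopes, and the resolvent identity gives
\[
\xi_j^2=r_{j-1}f_j(1+f_jr_{j-1}f_j)^{-1}f_jr_{j-1}.
\]

For (2), let $J$ be the inclusion of the first summand of $W=\bC^d\oplus(\bC^d)^m$. Consider the flag given by $W_0=0$, $W_{m+1}=W$, and
\[
W_j=\{(f_1h_1+\cdots+f_jh_j;\,h_1,\ldots,h_j,0,\ldots,0):h_i\in\bC^d\}\qquad(1\le j\le m).
\]
Let $Q_j$ be the projection onto $W_j\ominus W_{j-1}$. For $j\le m$, the space $W_j$ is the graph of the row $a=(f_1\ \cdots\ f_j)$, so the compression by $J$ of the projection onto $W_j$ is $aa^*(1+aa^*)^{-1}=1-r_j$. Thus $\xi_j=|Q_jJ|$.

Use primes for the objects built in the same way from $f_j'=uf_ju^*$, so that $\xi_j'=u\xi_ju^*$. Define $Z$ on $W$ by $Z(h;h_1,\ldots,h_m)=(\sum_j(f_j'-f_j)h_j;0,\ldots,0)$. Then $(1+Z)W_j=W_j'$ and $(1-Z)W_j'=W_j$. For $i>j$, it follows that $Q_i'Q_j=-Q_i'ZQ_j$ and $Q_iQ_j'=Q_iZQ_j'$. Therefore
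\[
\sum_j\hs{Q_j-Q_j'}^2=2\sum_{i>j}\left(\hs{Q_i'Q_j}^2+\hs{Q_iQ_j'}^2\right)\le4\hs{Z}^2.
\]
Since $\hs{Z}^2=\sum_j\hs{[u,f_j]}^2$, Fact \ref{ineq}(1) finishes the proof.
\end{proof}

\begin{prop}\label{irred}
Let $\Lambda$ have property \textup{(T)} and let $z\in\Lambda$. If $\Lambda$ has a representation $\pi$ in a matrix ultraproduct with $\tau(\pi(z))=0$, then it has an irreducible one $\rho$ with $\operatorname{Re}\tau(\rho(z))\le0.995$.
\end{prop}

\begin{proof}
Fix weights $c_g>0$ with $\sum_{g\in\Lambda}c_g=1$. We often omit the index $n$. For self-adjoint $x\in M_d(\bC)$, where $d=d_n$, put
\begin{align*}
\mathcal E(x)&=\sum_gc_g\hs{[\pi_n(g),x]}^2,\\
\mathcal F(x)&=\sum_{g,h}c_gc_h\hs{(\pi_n(g)\pi_n(h)-\pi_n(gh))x}^2.
\end{align*}
Note that $\mathcal F(x)$ is a positive linear functional of $x^2$, and that $\mathcal F(1)\le\epsilon_n^2d$ for some positive $\epsilon_n\to0$. Set $\theta=1/20$ and $e=(2-\pi_n(z)-\pi_n(z)^*)/4$. Then $0\le e\le1$, and $\Tr e\ge9\theta d$ for most $n$. Fix $\alpha>0$ with $32\sqrt\alpha\le\theta^3$, and so small that, in any unitary representation of $\Lambda$, a vector $\xi$ with $\sum_gc_g\|g\xi-\xi\|^2\le\sqrt\alpha\|\xi\|^2$ is within $\theta\|\xi\|/8$ of the invariant vectors.

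\medskip
\noindent\textbf{Step 1: Choosing projections of least rank.} Given projections $f_1,\ldots,f_{j-1}$, use the notation of Lemma \ref{GS} and put $y_j=(er_{j-1}+r_{j-1}e)/2$, a self-adjoint contraction. Call a nonzero projection $f$ \textbf{$j$-admissible} if
\[
\mathcal E(f)\le\alpha\Tr f\quad\text{and}\quad\Tr(fy_j)\ge\theta\Tr f.
\]
Since $\Tr(fy_j)\le\hs{ef}\hs{r_{j-1}f}$, such an $f$ satisfies
\begin{equation}\label{adm}
\Tr(ef)\ge\theta^2\Tr f\quad\text{and}\quad\hs{r_{j-1}f}^2\ge\theta^2\Tr f.
\end{equation}
As long as there is a $j$-admissible projection, let $f_j$ be one of least rank. By Lemma \ref{GS}(1), $\Tr\xi_j^2\ge\frac12\theta^2\Tr f_j$. So the process stops, say after $m$ steps, and $\sum_j\Tr f_j\le2d/\theta^2$. The lemma now gives
\[
\sum_j\mathcal E(\xi_j)\le16\alpha d/\theta^2\le\sqrt\alpha\,\theta d/2,\qquad\sum_j\mathcal F(\xi_j)\le\epsilon_n^2d.
\]
The identity is not $(m+1)$-admissible, so $\Tr(er_m^2)\le\Tr(er_m)<\theta d$. Expanding $r_j^2=(r_{j-1}-\xi_j^2)^2$ shows that $\Tr(e(r_{j-1}^2-r_j^2))\le2\Tr(\xi_j^2y_j)$, and summing gives $\sum_j\Tr(\xi_j^2y_j)\ge4\theta d$. Hence $\sum_j\Tr(\xi_j^2(y_j-3\theta))\ge\theta d$. For most $n$, there is therefore an index $j$ with
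\[
\Tr(\xi_j^2(y_j-3\theta))>\mathcal E(\xi_j)/\sqrt\alpha+\mathcal F(\xi_j)/\epsilon_n.
\]
Fix this $j$, and write $\xi=\xi_j$, $y=y_j$, and $s=\rank f_j$. The left side is at most $\Tr\xi^2$, so
\begin{equation}\label{xi}
\begin{gathered}
\Tr(\xi^2y)\ge3\theta\Tr\xi^2,\qquad\mathcal E(\xi)\le\sqrt\alpha\Tr\xi^2,\qquad\mathcal F(\xi)\le\epsilon_ns,\\
\theta^2s/2\le\Tr\xi^2\le\Tr\xi\le s.
\end{gathered}
\end{equation}

\medskip
\noindent\textbf{Step 2: Making $\xi$ invariant.} Let $\cH$ be the Hilbert space ultraproduct of the spaces $M_d(\bC)$ with the norms $s^{-1/2}\hs{\cdot}$. Let $L_g$ and $R_g$ be the unitaries on $\cH$ induced by $x\mapsto\pi_n(g)x$ and $x\mapsto x\pi_n(g)^*$. The closed subspace
\[
\cH_0=\{x\in\cH:L_gL_hx=L_{gh}x\text{ and }R_gR_hx=R_{gh}x\text{ for all }g,h\}
\]
is preserved by every $L_g$ and $R_g$, so $g\mapsto L_gR_g$ is a unitary representation of $\Lambda$ on $\cH_0$. By \eqref{xi}, $\xi$ defines a vector of $\cH_0$, and its projection $\eta$ onto the invariant vectors satisfies $\|\xi-\eta\|\le\theta\|\xi\|/8$.

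The positive contractions of trace at most $s$ form a convex, conjugation invariant set containing $\xi$. The ultraproduct of these sets is closed in $\cH$, so we may represent $\eta$ by such matrices, again denoted by $\eta$. Since $\eta$ is invariant and lies in $\cH_0$, we have $\mathcal E(\eta)+\mathcal F(\eta)=o(s)$. Moreover, with norms taken in $\cH$,
\begin{equation}\label{eta}
\lim\frac1s\Tr(\eta^2(y-2\theta))\ge\theta\|\xi\|^2-4\|\xi\|\|\xi-\eta\|\ge\frac{\theta^3}4.
\end{equation}

\medskip
\noindent\textbf{Step 3: Passing to a projection.} Put $p_\lambda=1_{(\lambda,\infty)}(\eta^2)$. Then $\int_0^1p_\lambda\,d\lambda=\eta^2$ and $\Tr p_\lambda\le s/\sqrt\lambda$. Since $1/\sqrt\lambda$ is integrable at $0$, \eqref{eta} gives $\lambda_0>0$, independent of $n$, such that for most $n$
\[
\int_{\lambda_0}^1\Tr(p_\lambda(y-2\theta))\,d\lambda\ge\theta^3s/8.
\]
By Fact \ref{ineq}(2), there are positive $\delta_n\to0$ with
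\[
\int_0^1(\mathcal E(p_\lambda)+\mathcal F(p_\lambda))\,d\lambda\le2\sqrt{s\,\mathcal E(\eta)}+\mathcal F(\eta)\le\delta_n^2s.
\]
So, for most $n$, some $p=p_\lambda$ with $\lambda\ge\lambda_0$ satisfies $\Tr(p(y-2\theta))>(\mathcal E(p)+\mathcal F(p))/\delta_n$. It follows that
\begin{equation}\label{p}
\Tr(py)\ge2\theta\Tr p,\qquad\mathcal E(p)+\mathcal F(p)\le\delta_n\Tr p,\qquad0<\Tr p\le s/\sqrt{\lambda_0}.
\end{equation}

\medskip
\noindent\textbf{Step 4: Finding a minimal projection.} By \eqref{p}, the compressions $p\pi_n(g)p$ define a representation of $\Lambda$ in the matrix ultraproduct $\prod_\cU pM_d(\bC)p$, whose normalized trace we now call $\tau$. Let $N$ be its relative commutant. As $\tau(pyp)\ge2\theta$, the spectral projection $t_0=1_{(\theta,\infty)}(E_N(pyp))$ is nonzero.

Let $t\le t_0$ be any nonzero projection in $N$, and lift it to projections $t_n\le p$. We have $\tau(tpyp)>\theta\tau(t)$. Also $\mathcal E(t_n)=o(\Tr t_n)$, because $t\in N$ and $\mathcal E(p)=o(\Tr p)$. Thus $t_n$ is $j$-admissible for most $n$. The choice of $f_j$ forces $\Tr t_n\ge s$, and so $\tau(t)\ge\sqrt{\lambda_0}$.

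In view of this lower bound, we may take $t$ to be a minimal projection of $N$. Then $\rho_n(g)=t_n\pi_n(g)t_n$ defines an irreducible representation $\rho$ in $\prod_\cU t_nM_d(\bC)t_n$. Finally, \eqref{adm} applied to $t_n$ gives $\operatorname{Re}\tau(\rho(z))\le1-2\theta^2=0.995$.
\end{proof}

\section{Existence of finite quotients}

In this section we prove Theorem \ref{group}. Fix a finitely presented group $G$. Let $k$ be a finite field of characteristic $2$ whose order $q$ is large, depending only on $G$. Let $\Lambda$ be the group of matrices over the group ring $k[G]$ of the block form
\[
\begin{pmatrix}A&B&x\\0&A'&c\\0&0&1\end{pmatrix},\qquad A\in\EL_6(k[G]),\quad A'\in\EL_3(k[G]),
\]
where $B$, $c$, and $x$ are arbitrary. We use three subgroups:
\begin{itemize}
\item $L=\EL_6(k[G])$, placed in the upper left corner;
\item $H\le L$, generated by the $e_{ij}(r)$ with $j\ne1$;
\item $K$, the normal subgroup defined by $A=1$.
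\end{itemize}
Thus $\Lambda=KL$, and $H\cong\EL_5(k[G])\ltimes k[G]^5$ fixes the first standard basis vector $e_1$. For $x\in k[G]^6$, let $\zeta(x)\in K$ be the matrix which differs from the identity only by its block $x$. The map $\zeta$ is a homomorphism into the center of $K$, and $\gamma\zeta(x)\gamma^{-1}=\zeta(\gamma x)$ for $\gamma\in L$. For a word $w$, we set
\[
z_w=\zeta(e_1+we_1).
\]

\begin{lem}\label{kazhdan}
The groups $L$, $H$, $K$, and $\Lambda$ have property \textup{(T)}. Moreover, there is $\kappa$, independent of $q$, such that in any unitary representation of $L$ or of $H$, a vector moved at most $\delta$ by each elementary matrix in the group is within $\kappa\delta$ of an invariant vector.
\end{lem}

\begin{proof}
The assertions about $L$ and $H$ follow from Fact \ref{T} for the ring $\mathbb Z[t][G]$, which maps onto $k[G]$ for every $q$. In $K$, the block $A'$ together with the column $c$, or together with one row of $B$, gives a subgroup with property (T), again by Fact \ref{T}. Each $\zeta(x)$ is the commutator of an element from block $B$ and one from block $c$. So $K$ is a finite product of these seven subgroups, with repetitions. Hence $K$ and $\Lambda=KL$ have property (T).
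\end{proof}

For the next three lemmas, let $\rho$ be an irreducible representation of $\Lambda$ in a matrix ultraproduct $M$, and write $\gamma\cdot x=\rho(\gamma)x\rho(\gamma)^*$. Let $D$ be the center of $N=\rho(K)'\cap M$. Then $D$ contains every $\rho(\zeta(x))$ and is preserved by $L$. Irreducibility implies that the fixed algebra $D^L$ is $\bC$. Let $P$ be the group of self-adjoint unitaries in the abelian algebra $D^H$.

The stabilizer of $e_1$ in $\SL_6(k)\le L$ is contained in $H$. So for $v\in P$ we may define a family $(v_a)_{a\in k^6}$ by $v_0=1$ and $v_{\sigma e_1}=\sigma\cdot v$ for $\sigma\in\SL_6(k)$. We measure how nearly $a\mapsto v_a$ is a homomorphism by
\[
\beta(v)=\tau(v_{e_1}v_{e_2}v_{e_1+e_2}).
\]
Below, $\av$ denotes the average over $k^6$, and $o(1)$ denotes a quantity tending to $0$ as $q\to\infty$, uniformly in $\rho$ and $v$.

\begin{lem}\label{sample}
For $v\in P$, put
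\[
m_1=\av_av_a,\qquad m_2=\av_{a,b}v_av_bv_{a+b},\qquad m_3=\av_av_av_{a+e_1}.
\]
Then $\|m_1-\tau(v)\|_2$, $\|m_2-\beta(v)\|_2$, and $\|m_3-E_{D^H}(m_3)\|_2$ are all $o(1)$.
\end{lem}

\begin{proof}
Write any one of the three averages as $m=\av_{a,b}y(a,b)$, and let $m'$ be the average of $y(a,b)$ over $a,b\in U=k^5\times\{0\}$. The subgroup $\Gamma\le H$ generated by the $e_{i6}(r)$ is normalized by $\SL_5(k)$, which is transitive on $U\setminus\{0\}$. So $\Gamma$ fixes $v_a$ for every $a\in U$, and hence fixes $m'$.

Since $\SL_6(k)$ is transitive on linearly independent $5$-tuples, $\tau(y(a,b)y(a',b'))$ has the same value whenever $e_1,a,b,a',b'$ are linearly independent. If each of $a,b,a',b'$ is drawn independently and uniformly from $U$ or from $k^6$, linear independence fails with probability at most $q^{-4}+\cdots+q^{-1}\le2/q$. Thus $\tau(m^2)$, $\tau(mm')$, and $\tau(m'^2)$ are all within $4/q$ of that common value, and $\|m-m'\|_2^2\le16/q$. Every element of $\Gamma$ therefore moves $m$ by at most $8/\sqrt q$.

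The permutation matrix exchanging $e_j$ and $e_6$ lies in $\SL_6(k)$ and conjugates $e_{ij}(r)$ into $\Gamma$. It fixes $m_1$ and $m_2$, and it fixes $m_3$ if $j\ne1$. By Lemma \ref{kazhdan}, $m_1$ and $m_2$ are within $8\kappa/\sqrt q$ of $D^L=\bC$, and $m_3$ is within $8\kappa/\sqrt q$ of $D^H$. Finally, $\tau(m_1)=\tau(v)+o(1)$ and $\tau(m_2)=\beta(v)+o(1)$ by transitivity.
\end{proof}

Set $\epsilon=10^{-3}$. The next lemma uses the Fourier analysis of the linearity test from \cite{BCHKS}, and it determines our choice of $q$.

\begin{lem}\label{decode}
If $q$ is large enough, then for every $v\in P$ with $\beta(v)\ge1-2\epsilon$:
\begin{enumerate}
\item either $\tau(v)\ge1-4\epsilon$ or $\tau(v)\le4\epsilon$;
\item there is $v'\in P$ with $\tau(vv')\ge1-4\epsilon$ and $\beta(v')\ge1-\epsilon/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $(D,\tau)$ with $L^\infty(X,\mu)$. For a character $\chi:k^6\to\{\pm1\}$, put $\hat v_\chi=\av_a\chi(a)v_a$. Pointwise on $X$, we have
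\[
\sum_\chi\hat v_\chi^2=1,\qquad m_2=\sum_\chi\hat v_\chi^3\le\max_\chi\hat v_\chi,\qquad m_3=\sum_\chi\hat v_\chi^2\,\chi(e_1).
\]
The set $X_0=\{m_2\ge1-3\epsilon\}$ is $\SL_6(k)$-invariant, and has measure $1-o(1)$ by Lemma \ref{sample}. For $x\in X_0$, there is a unique character $\chi_x$ with $\hat v_{\chi_x}(x)\ge1-3\epsilon$, that is, with
\begin{equation}\label{near}
\av_a|v_a(x)-\chi_x(a)|\le3\epsilon.
\end{equation}
A character has mean $0$ or $1$, so $m_1$ is within $3\epsilon$ of $\{0,1\}$ on $X_0$. Since $\|m_1-\tau(v)\|_2=o(1)$, this proves (1).

For (2), let $u_a(x)=\chi_x(a)$ on $X_0$ and $u_a(x)=1$ elsewhere. Then $u_au_b=u_{a+b}$, and uniqueness of $\chi_x$ gives $\sigma\cdot u_a=u_{\sigma a}$ for $\sigma\in\SL_6(k)$. On $X_0$ we have $m_3u_{e_1}\ge2(1-3\epsilon)^2-1>1/2$. Put $v'=\sgn E_{D^H}(m_3)\in P$, where $\sgn0=1$. By Lemma \ref{sample}, $\|v'-u_{e_1}\|_2=o(1)$, and hence $\|v'_a-u_a\|_2=o(1)$ uniformly in $a$. Consequently $\beta(v')=1-o(1)$, and \eqref{near} gives
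\[
\tau(vv')=\av_a\tau(v_au_a)+o(1)\ge1-3\epsilon-o(1).\qedhere
\]
\end{proof}

Fix such a $q$ from now on. In place of internality, we need only the following soft statement.

\begin{lem}\label{definable}
For every $\delta>0$, there are sets $P_n$ of self-adjoint unitaries in $M_{d_n}(\bC)$ such that $P\subseteq\prod_\cU P_n$ and every element of $\prod_\cU P_n$ is within $\delta$ of an element of $P$ in $2$-norm.
\end{lem}

\begin{proof}
Take finite generating sets $\Sigma_K$ and $\Sigma_H$ of $K$ and $H$, with a common property (T) constant $C$ as in Section 3, and put $\nu=\delta/(10C)$. Let $B_n$ be the set of contractions $y$ with $\|[\rho_n(s),y]\|_2<\nu$ for all $s\in\Sigma_K$. Then $\prod_\cU B_n$ contains the unit ball of $N$ and lies within $C\nu$ of it. Let $P_n$ be the set of self-adjoint unitaries $x\in B_n$ such that
\[
\|[\rho_n(s),x]\|_2<\nu\quad(s\in\Sigma_H),\qquad\|[x,y]\|_2\le3C\nu\quad(y\in B_n).
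\]
If $v\in P$, then $\|[v,y]\|_2\le2C\nu$ for all $y\in\prod_\cU B_n$. So any lift of $v$ by self-adjoint unitaries lies in $P_n$ for most $n$.

Now let $x\in\prod_\cU P_n$. Then $\|x-E_N(x)\|_2\le C\nu$, and conjugation by any unitary of $N$ moves $E_N(x)$ by at most $3C\nu$. The closed convex hull of these conjugates meets $D$, so $\|x-E_D(x)\|_2\le4C\nu$. As $E_D$ is $H$-equivariant, $\Sigma_H$ moves $E_D(x)$ by at most $\nu$. Thus $h=E_{D^H}(x)$ is within $5C\nu$ of $x$. No self-adjoint unitary is closer to $h$ than $\sgn h\in P$ is, so $\|x-\sgn h\|_2\le10C\nu=\delta$.
\end{proof}

\begin{prop}\label{finite}
If $\Lambda$ has an irreducible representation $\rho$ in a matrix ultraproduct with $\operatorname{Re}\tau(\rho(z_w))\le0.995$, then $w$ survives in $G$.
\end{prop}

\begin{proof}
Let $S=\{v\in P:\beta(v)\ge1-\epsilon\}$. For $v,v'\in S$, we have $\beta(vv')\ge\beta(v)+\beta(v')-1\ge1-2\epsilon$. By Lemma \ref{decode}(1), $\|v-v'\|_2$ is either less than $0.1$ or greater than $1.4$. The first alternative is thus an equivalence relation on $S$. Let $\Omega$ be the set of its classes.

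We next let $G$ act on $\Omega$. By Whitehead's lemma, a diagonal matrix of size at least $2$, with entries in $G$ whose product lies in $[G,G]$, is a product of elementary matrices. Hence
\[
\Delta=\{\diag(g_1,\ldots,g_6):g_i\in G,\ g_1=g_2,\ g_1\cdots g_6\in[G,G]\}
\]
is a subgroup of $L$, and the kernel of the surjection $\Delta\to G$ given by $g_1$ lies in $H$. The group $\Delta$ normalizes $H$, so it preserves $P$. It commutes with the copy of $\SL_2(k)$ in the first two coordinates, so it preserves $\beta$. Thus $G$ acts isometrically on $S$, and therefore acts on $\Omega$.

The element $v=\rho(\zeta(e_1))$ lies in $P$ and has $v_a=\rho(\zeta(a))$, so $\beta(v)=1$. Its image under $w$ is $\rho(\zeta(we_1))$, whose squared distance from $v$ is $2-2\operatorname{Re}\tau(\rho(z_w))\ge0.01$. So $w$ acts nontrivially on $\Omega$.

It remains to show that this action is an ultraproduct of actions on finite sets. Choose $\sigma,\sigma'\in\SL_6(k)$ sending $e_1$ to $e_2$ and to $e_1+e_2$ respectively. Take $P_n$ from Lemma \ref{definable} with $\delta=\epsilon/6$, and let
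\[
S_n=\{x\in P_n:\operatorname{Re}\tau(x(\sigma\cdot x)(\sigma'\cdot x))>1-\epsilon/2\},
\]
where, for a matrix $x$, the expression $\gamma\cdot x$ means $\rho_n(\gamma)x\rho_n(\gamma)^*$. The trace in this formula is $3$-Lipschitz in $x$, so every element of $\prod_\cU S_n$ is within $\delta$ of an element of $S$. By Lemma \ref{decode}(2), $\prod_\cU S_n$ meets every class in $\Omega$.

No two points of $\prod_\cU S_n$ are at a distance in $[1/2,1]$, so the same is true of $S_n$ for most $n$. For such $n$, being at distance less than $1/2$ is an equivalence relation on $S_n$. Its set of classes $\Omega_n$ is finite, because $U(d_n)$ is compact. Sending a sequence of classes $([x_n])$ to the class of an element of $S$ within $\delta$ of $(x_n)$ defines a bijection from the set-theoretic ultraproduct of the $\Omega_n$ onto $\Omega$.

For each generator $g$ of $G$, choose a preimage $\tilde g\in\Delta$. Define a binary relation on $\Omega_n$ by relating two classes if they have representatives $x,x'$ with $\|\tilde g\cdot x-x'\|_2<1/2$. By the gap in the distances in $S$, our bijection carries the ultraproduct of these relations to the graph of $g$ on $\Omega$. Since $G$ is finitely presented, \L o\'s's theorem shows that, for most $n$, these relations are graphs of permutations of $\Omega_n$ which satisfy the relators of $G$ and do not satisfy $w=1$. Hence $w$ survives.
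\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
The group $\Lambda$ is finitely generated by Lemma \ref{kazhdan}. True equalities between words in $G$ can be effectively enumerated, and hence so can true equalities between matrices over $k[G]$. We can therefore enumerate the trivial words of $\Lambda$ and, given $w$, search for a word representing $z_w$.

If $w$ is nontrivial in a finite quotient $Q$ of $G$, then $z_w$ has nontrivial image in the finite group $\operatorname{GL}_{10}(k[Q])$, and so has trace zero in its regular representation. Thus (1) implies (2). Constant sequences show that (2) implies (3). Finally, (3) implies (1) by Propositions \ref{irred} and \ref{finite}.
\end{proof}

\end{document}
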